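\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,colonequals}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{HW}{Hypothesis HW}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bc}{\bm{c}}
\newcommand{\bx}{\bm{x}}
\newcommand{\eps}{\epsilon}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\defeq}{\colonequals}
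\newcommand{\sq}{\operatorname{sq}}
\newcommand{\mcal}{\mathcal}
\newcommand{\mf}{\mathfrak}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Sums of three cubes and the Riemann hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 11P05; Secondary 11D45, 11G40, 11M26, 11P55}
\keywords{Cubic form, delta method, sums of three cubes, Hasse--Weil $L$-functions}

\begin{abstract}
Let $N(X)$ be the number of integral zeros of $x_1^3+\dots+x_6^3$ of height at most $X$.
Assuming analytic continuation and the Riemann hypothesis for certain Hasse--Weil $L$-functions, we prove that $N(X)\ll X^3(\log X)^{1/4}$.
It follows that $\gg Z/(\log Z)^{1/4}$ integers up to $Z$ are sums of three positive cubes.
Hooley and Heath-Brown obtained $X^{3+\eps}$ in this setting, and Wang removed the $\eps$ by also assuming the Ratios and Square-free Sieve Conjectures.
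We use neither conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Let $F\defeq x_1^3+\dots+x_6^3$, and for reals $X\ge 2$ let
\[
N_F(X)\defeq \#\{\bx\in \ZZ^6\cap[-X,X]^6: F(\bx)=0\}.
\]
The planes on the fourfold $F=0$ force $N_F(X)\gg X^3$, and conjectures of Hooley \cite{Hoo86a} and Manin \cite{FMT} predict that this is the true order.
A matching upper bound would show that a positive proportion of integers are sums of three positive cubes.
For comparison, Hua's inequality gives $N_F(X)\ll_\eps X^{7/2+\eps}$, and Wooley \cite{Woo} has represented $\gg Z^{0.917}$ integers up to $Z$.

One can get much closer conditionally, by the delta method of \cite{DFI,HB96}.
Let $w\in C_c^\infty(\RR^6)$ vanish near $\bm0$, and put $Y\defeq X^{3/2}$.
In the form recorded in \cite[\S1]{Wan}, the method gives
\begin{equation}
\label{EQN:delta}
(1+O_A(Y^{-A}))\sum_{\bx\in\ZZ^6:\,F(\bx)=0} w(\bx/X)=\sum_{\bc\in\ZZ^6}\Sigma_{\bc},
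\qquad
\Sigma_{\bc}\defeq Y^{-2}\sum_{n\ge1} n^{-6}S_{\bc}(n)I_{\bc}(n),
\end{equation}
where
\begin{align*}
S_{\bc}(n)&\defeq \sum_{a\in(\ZZ/n\ZZ)^\times}\,\sum_{\bx\in(\ZZ/n\ZZ)^6} e_n(aF(\bx)+\bc\cdot\bx),\\
I_{\bc}(n)&\defeq \int_{\RR^6} w(\bx/X)\,h(n/Y,F(\bx)/Y^2)\,e(-\bc\cdot\bx/n)\,d\bx,
\end{align*}
and $h$ is the smooth kernel of \cite{HB96}.
Let $V_{\bc}\subseteq\PP^5$ be given by $F(\bx)=\bc\cdot\bx=0$.
It is singular exactly when $\bc$ is a zero of the form
\[
F^\vee(\bc)\defeq \prod_{\eps_2,\dots,\eps_6=\pm1}\bigl(c_1^{3/2}+\eps_2c_2^{3/2}+\dots+\eps_6c_6^{3/2}\bigr)\in\ZZ[\bc],
\]
which has degree $48$ and is monic in $c_1$.
Wang \cite[Corollary~1.2]{Wan} has evaluated the singular part of \eqref{EQN:delta} unconditionally: for a constant $\kappa_w$,
\begin{equation}
\label{EQN:dual}
\sum_{\bc\in\ZZ^6:\,F^\vee(\bc)=0}\Sigma_{\bc}=\kappa_wX^3+O_{w,\eps}(X^{11/4+\eps}).
\end{equation}

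Our subject is the rest of \eqref{EQN:delta}.
If $F^\vee(\bc)\ne0$, then $V_{\bc}$ is a smooth cubic threefold.
Let
\[
L(s,V_{\bc})=\prod_p\prod_{1\le j\le10}(1-\alpha_{\bc,j}(p)p^{-s})^{-1}
\]
be the Hasse--Weil $L$-function of $H^3(V_{\bc})$, centered at $s=1/2$, and let $q_{\bc}$ be its conductor.
This is also the $L$-function of an abelian fivefold over $\QQ$, the intermediate Jacobian.
We have $\abs{\alpha_{\bc,j}(p)}\le1$ and $\log q_{\bc}\ll\log(2\norm{\bc})$, and if $p\nmid 6F^\vee(\bc)$ then
\begin{equation}
\label{EQN:trace}
\sum_j\alpha_{\bc,j}(p)=-p^{-3/2}E_{\bc}(p),
\qquad E_{\bc}(p)\defeq \abs{V_{\bc}(\FF_p)}-\abs{\PP^3(\FF_p)}.
\end{equation}
Write $\Gamma_{\CC}(s)\defeq 2(2\pi)^{-s}\Gamma(s)$.

\begin{HW}
For each $\bc\in\ZZ^6$ with $F^\vee(\bc)\ne0$, the function
$\xi(s)\defeq q_{\bc}^{s/2}\Gamma_{\CC}(s+\frac12)^5L(s,V_{\bc})$
is entire of finite order, satisfies $\xi(s)=\pm\xi(1-s)$, and has all its zeros on $\Re(s)=\frac12$.
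\end{HW}

\begin{theorem}
\label{THM:main}
Assume Hypothesis~HW. Then $N_F(X)\ll X^3(\log X)^{1/4}$.
\end{theorem}

Hooley \cite{Hoo86b,Hoo97} and Heath-Brown \cite{HB98} proved $N_F(X)\ll_\eps X^{3+\eps}$ under Hypothesis~HW.\footnote{Their formulation also tolerates poles on the edges of the critical strip. No such poles are expected in odd weight, and we do not allow them.}
Wang \cite{WanR} proved $N_F(X)\ll X^3$ after adding three assumptions:
automorphy and GRH for further $L$-functions,
a second-moment estimate for $1/L(s,V_{\bc})$ coming from the Ratios Conjectures,
and the Square-free Sieve Conjecture for $F^\vee$.
Theorem~\ref{THM:main} shows that dropping all three costs at most $(\log X)^{1/4}$.
As far as we know, it is the first bound within a power of $\log X$ of the truth under Hypothesis~HW alone.

\begin{corollary}
Assume Hypothesis~HW.
\begin{enumerate}
\item If $r_3(a)$ counts representations of $a$ as a sum of three positive cubes, then for $Z\ge8$,
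\[
\sum_{a\le Z}r_3(a)^2\ll Z(\log Z)^{1/4},
\qquad
\#\{a\le Z: r_3(a)>0\}\gg \frac{Z}{(\log Z)^{1/4}}.
\]
In particular, the reciprocals of the sums of three positive cubes have divergent sum.
\item If $F_1,\dots,F_6$ are nonzero integers, then $F_1x_1^3+\dots+F_6x_6^3$ has $O(X^3(\log X)^{1/4})$ integral zeros in $[-X,X]^6$, with an absolute implied constant.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), note that $\sum_{a\le Z}r_3(a)^2\le N_F(Z^{1/3})$ and $\sum_{a\le Z}r_3(a)\gg Z$, and apply Cauchy.
For (2), let $f(\alpha)\defeq\sum_{\abs{x}\le X}e(\alpha x^3)$.
By H\"older, $\int_0^1\prod_j\abs{f(F_j\alpha)}\,d\alpha\le\int_0^1\abs{f}^6=N_F(X)$.
\end{proof}

We deduce Theorem~\ref{THM:main} from \eqref{EQN:dual} and the following result.

\begin{theorem}
\label{THM:generic}
Assume Hypothesis~HW.
Let $w(\bx)=w_1(x_1)\cdots w_6(x_6)$, where each $w_j$ is smooth and supported in $[\frac12,3]$ or in $[-3,-\frac12]$.
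Then
\[
\sum_{\bc\in\ZZ^6:\,F^\vee(\bc)\ne0}\abs{\Sigma_{\bc}}\ll_w X^3(\log X)^{1/4}.
\]
\end{theorem}

Here is the idea of the proof.
The Dirichlet series of $n^{-7/2}S_{\bc}(n)$ resembles $1/L(s,V_{\bc})$.
To lose only logarithms in a contour shift, one would want negative moments of $L(s,V_{\bc})$ at distance about $1/\log X$ from the critical line.
These are sensitive to clusters of zeros; see \cite{BF,BFH} for the case of $\zeta(s)$.

We avoid negative moments altogether.
Only moduli $n\ll X^{3/2}$ occur in \eqref{EQN:delta}, and such an $n$ has $O(2^j)$ prime factors whose logarithm is of order $2^{-j}\log X$.
The Euler product over those primes can therefore be replaced by a Taylor polynomial of degree $O(2^j)$.
The result, $\Phi_{\bc}(t)$, has no poles, and we use it on the critical line itself.
If the primes below $X^{2^{1-j}}$ behave typically at $(\bc,t)$, then Hypothesis~HW shows that all the larger primes together contribute at most $\exp(O(2^j))$ to $\Phi_{\bc}(t)$.
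Atypical behavior at scale $j$ has probability at most $\exp(-\delta j2^j)$, which outweighs this loss.

Our bound is uniform in the length of the sum over $n$, and this is what lets us dispense with the square-free sieve.
Large primes dividing $F^\vee(\bc)$, even to a high power, shorten the sum and otherwise cost only a bounded factor for almost all $\bc$.

The averaging over scales follows Soundararajan \cite{SouM} and Harper \cite{Har}, with truncated exponentials as in \cite{RS}.
Choosing the scale in terms of $t$ is in the spirit of work on the Mertens function \cite{MM,SouP}.
Wang \cite[\S1]{WanR} suggested that the methods of \cite{SouM,Har} should yield partial results toward his second-moment hypothesis, and \cite{WX} raises a related question for Dirichlet characters.
Lemma~\ref{LEM:local}(2), Lemma~\ref{LEM:local}(4) and Lemma~\ref{LEM:integral} are weak forms of estimates in \cite{WanR}; we include their short proofs.

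\begin{remark}
Theorem~\ref{THM:main} is conditional, and it falls short of positive density.
The factor $(\log X)^{1/4}$ enters only once, in \eqref{INEQ:quarter}, as the first absolute moment of a random Euler product.
Lowering it seems to require cancellation over $t$ or over $\bc$, which we do not detect.
\end{remark}

The remaining sections are arranged as follows.

\S\ref{SEC:local} splits $S_{\bc}(n)$ into a good part and a bad part.

\S\ref{SEC:bad} reduces the bad part, unconditionally, to small moduli.

\S\ref{SEC:integral} bounds $I_{\bc}(n)$ and its derivatives with no loss of $X^\eps$.

\S\ref{SEC:Euler} constructs $\Phi_{\bc}(t)$ and bounds it pointwise, using Hypothesis~HW.

\S\ref{SEC:mean} averages $\abs{\Phi_{\bc}(t)}$ over $\bc$ in boxes and residue classes.

\S\ref{SEC:end} combines these results to prove Theorems~\ref{THM:generic} and~\ref{THM:main}.

\subsection{Conventions}

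We write $e(t)\defeq e^{2\pi it}$, $e_n(t)\defeq e(t/n)$, and $\norm{\bc}\defeq\max_j\abs{c_j}$.
The letter $p$ denotes a prime, and $\sq(c)$ is the square-full part of an integer $c\ne0$.
For a periodic function of $\bc$, the symbol $\EE$ denotes its mean over a period (except in \S\ref{SEC:mean}, where we condition on a residue class).

From now on $w$ is as in Theorem~\ref{THM:generic}, $X$ is sufficiently large, and $\eta\defeq1/100$.
Implied constants may depend on $w$, on a small $\eps>0$, and on a large $A>0$.
We fix $M\ll1$ such that $I_{\bc}(n)=0$ for all reals $n\ge MY$; this is possible since $h(r,y)=0$ for $r>\max(1,2\abs{y})$.

\section{Exponential sum background}
\label{SEC:local}

Let $S^\natural_{\bc}(n)\defeq n^{-7/2}S_{\bc}(n)$.
This is real, multiplicative in $n$, and periodic in $\bc$ modulo $n$.
We quote two facts from \cite[\S5 and \S7]{Wan}.
If $p\ge5$ and $p\nmid\bc$, then
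\begin{equation}
\label{EQN:S-via-E}
S^\natural_{\bc}(p)=p^{-3/2}E_{\bc}(p)+O(p^{-1/2}).
\end{equation}
For all $n$ and $\bc$, a bound of Hooley and Heath-Brown gives
\begin{equation}
\label{INEQ:HHB}
n^{-1/2}S^\natural_{\bc}(n)\ll n^\eps\prod_{j:\,c_j\ne0}\sq(c_j)^{1/4}\prod_{j:\,c_j=0}n^{1/6}.
\end{equation}
Since $F^\vee$ is monic of degree $48$ in $c_1$, we also have
\begin{equation}
\label{INEQ:roots}
\EE[\bm1_{p^k\mid F^\vee(\bc)}]\le 48\min(p^{-1},p^{-k/48})\qquad(k\ge1).
\end{equation}
(If $p^k\mid F^\vee(\bc)$, then $c_1$ lies within $p$-adic distance $p^{-k/48}$ of one of $48$ roots.)

\begin{lemma}
\label{LEM:local}
Let $l\ge1$. There is an absolute constant $K\ge1$ such that the following hold.
\begin{enumerate}
\item $\EE[S^\natural_{\bc}(p)]\ll p^{-5/2}$ and $\EE[S^\natural_{\bc}(p^l)^2]\le1+O(1/p)$.
\item If $l\ge2$ and $S_{\bc}(p^l)\ne0$, then $p^{\lfloor l/2\rfloor}\mid F^\vee(\bc)$.
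\item Let $p\ge5$. If $l=1$, or if $p^2\nmid c_j$ for every $j$, then $\abs{S^\natural_{\bc}(p^l)}\le64p^{l/2}$.
\item Let $p\ge5$. Then $\abs{S^\natural_{\bc}(p)}\le K$ whenever $p\nmid F^\vee(\bc)$, and also for all but $O(p^4)$ of the other classes $\bc\bmod p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1):
Orthogonality gives $\EE[S_{\bc}(p)]=p-1$.
By \cite[Theorem~4.2]{Vau} we have $S_{\bm0}(p^j)\ll p^{5j}$, so $F$ has
$p^{5k}\sum_{0\le j\le k}p^{-6j}S_{\bm0}(p^j)=p^{5k}(1+O(1/p))$
zeros modulo $p^k$.
By Parseval and the evaluation of Ramanujan sums,
\[
\EE[S_{\bc}(p^l)^2]\le\sum_{\bx\bmod p^l}\bigl(p^{2l}\bm1_{p^l\mid F(\bx)}+p^{2l-2}\bm1_{p^{l-1}\mid F(\bx)}\bigr)=p^{7l}(1+O(1/p)).
\]

(2):
Let $k\defeq\lfloor l/2\rfloor$.
Shifting $(a,\bx)$ by $p^{l-k}(a',\bx')$ changes $aF(\bx)+\bc\cdot\bx$ by
$p^{l-k}(a'F(\bx)+(a\nabla F(\bx)+\bc)\cdot\bx')$ modulo $p^l$.
Averaging over $a'$ and $\bx'$, we see that some pair $(a,\bx)$ has $F(\bx)\equiv0$ and $\bc\equiv-a\nabla F(\bx)$ modulo $p^k$.
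But $F^\vee(-a\nabla F(\bx))=(3a)^{48}\prod(x_1^3\pm\dots\pm x_6^3)$ is a multiple of $F(\bx)$.

(3):
It suffices to bound $\sum_{x\bmod p^l}e_{p^l}(ax^3+cx)$ by $2p^{l/2}$ for $p\nmid a$.
For $l=1$ this is Weil's bound.
If $l\ge2$ and $p\nmid c$, there are at most two critical points, both non-degenerate, and each contributes a term of modulus $p^{l/2}$.
If $l\ge2$ and $p\,\|\,c$, the terms with $p\nmid x$ cancel, and the others sum to $p$ if $l=2$ and to $0$ if $l\ge3$.

(4):
If $p\nmid F^\vee(\bc)$, use \eqref{EQN:S-via-E} and Deligne's bound $\abs{E_{\bc}(p)}\le10p^{3/2}$.
Suppose $p\mid F^\vee(\bc)$.
Discard $\bc$ if there are square roots $s_j\in\overline{\FF}_p$ of the $c_j$, and a nonempty proper subset $I\subset\{1,\dots,6\}$, with $\sum_{j\in I}s_j^3=\sum_{j\notin I}s_j^3=0$.
This removes $O(p^4)$ classes.

The singular points of $V_{\bc}$ over $\overline{\FF}_p$ are the points $[\bm s]$ with $s_j^2=c_j$ for all $j$ and $\sum s_j^3=0$.
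So for the remaining $\bc$ there is exactly one, it is $\FF_p$-rational, and $s_1\cdots s_6\ne0$.
The hyperplane $\bc\cdot\bm y=0$ is the orthogonal complement of the isotropic vector $\bm s$ for the non-degenerate form $\sum s_jy_j^2$.
The tangent cone at $[\bm s]$ is given by the induced form on $\bm s^\perp/\bm s$, which is again non-degenerate.

Thus $V_{\bc}$ has an equation $y_0G_2+G_3=0$ over $\FF_p$, where $G_2$, $G_3$ are forms in $y_1,\dots,y_4$ and $G_2=0$ is a smooth quadric in $\PP^3$.
The curve $G_2=G_3=0$ is smooth, since a relation $\nabla G_3=-y_0\nabla G_2$ at one of its points would give a second singular point of $V_{\bc}$.
So it is geometrically connected of genus $4$.
Projecting from $[\bm s]$ and using Weil's bound,
\[
E_{\bc}(p)=1-\#\{G_2=0\}+p\,\#\{G_2=G_3=0\}\ll p^{3/2}.\qedhere
\]
\end{proof}

\begin{definition}
Let $P_0$ be the product of the primes $p\le4K^2+3$.
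Call $p$ \emph{bad} for $\bc$ if $p\mid P_0F^\vee(\bc)$, and \emph{good} otherwise.
Let $b_{\bc}(n)\defeq S^\natural_{\bc}(n)$ if all prime factors of $n$ are good, and $b_{\bc}(n)\defeq0$ otherwise.
Let $\beta_{\bc}(d)\defeq d^{-1/2}\abs{S^\natural_{\bc}(d)}$ if all prime factors of $d$ are bad, and $\beta_{\bc}(d)\defeq0$ otherwise.
\end{definition}

Both functions are multiplicative, and their values at $n$ depend only on $\bc\bmod n$.
By Lemma~\ref{LEM:local}(2), $b_{\bc}$ is supported on square-free integers, and $\beta_{\bc}$ on divisors of $(P_0F^\vee(\bc))^3$.
For any finitely supported function $W$ on the positive integers,
\begin{equation}
\label{INEQ:split}
\Bigl|\sum_n \frac{S^\natural_{\bc}(n)}{n^{1/2}}W(n)\Bigr|
\le\sum_d\beta_{\bc}(d)\Bigl|\sum_n\frac{b_{\bc}(n)}{n^{1/2}}W(dn)\Bigr|.
\end{equation}

\begin{proposition}
\label{PROP:local-moments}
We have $\abs{b_{\bc}(p)}\le\min(K,\frac12p^{1/2})$, and
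\[
\EE[b_{\bc}(p)]\ll1/p,\qquad
\EE[b_{\bc}(p)^2]\le1+O(1/p),\qquad
\sum_{d\ge1}d^{1/8}\,\EE[\beta_{\bc}(d)]\ll1.
\]
\end{proposition}

\begin{proof}
By \eqref{INEQ:roots} and Lemma~\ref{LEM:local}(3)--(4),
\[
\EE[\abs{S^\natural_{\bc}(p)}\bm1_{p\mid F^\vee(\bc)}]\ll p^{-1}+p^{-2}p^{1/2}\ll p^{-1}.
\]
With Lemma~\ref{LEM:local}(1), this proves the claims on $b_{\bc}(p)$, and shows that $\EE[\beta_{\bc}(p)]\ll p^{-3/2}$.
For $l\ge2$, Cauchy and Lemma~\ref{LEM:local}(1)--(2) give $\EE[\beta_{\bc}(p^l)]\ll p^{-(l+1)/2}$.
So the last series is an Euler product with factors $1+O(p^{-5/4})$.
\end{proof}

\section{Bad moduli without a square-free sieve}
\label{SEC:bad}

Let $B(\bc)\defeq\sum_{d\le MY}\beta_{\bc}(d)$, and let
\[
\mf s(\bc)\defeq\prod_{j:\,c_j\ne0}\sq(c_j)^{1/4}\prod_{j:\,c_j=0}X^{1/4}.
\]
By \eqref{INEQ:HHB}, we have $\beta_{\bc}(d)\ll X^\eps\mf s(\bc)$ for $d\le MY$.
The divisor bound then gives
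\begin{equation}
\label{INEQ:B-crude}
B(\bc)\ll X^\eps\mf s(\bc)\qquad(\norm{\bc}\le X,\ F^\vee(\bc)\ne0).
\end{equation}
Since $\sum m^{-5/8}$ converges over square-full $m$, we have for $C\ge1$
\begin{equation}
\label{INEQ:s-moment}
\sum_{\norm{\bc}\le C}\mf s(\bc)^{\theta}\ll(C+X^{\theta/4})^6\qquad(\theta\in\{1,\tfrac32\}).
\end{equation}
The next lemma uses Erd\H{o}s's device of passing to a small divisor \cite{Erd}.

\begin{lemma}
\label{LEM:bad}
There are a constant $\delta>0$ and a function $R(\bc)\ge0$ with the following properties.
If $\norm{\bc}\le X$ and $F^\vee(\bc)\ne0$, then
\[
B(\bc)\ll\sum_{d\le X^\eta}\beta_{\bc}(d)+R(\bc).
\]
If $X^{3/8}\le C\le X$, then the sum of $R(\bc)$ over such $\bc$ with $\norm{\bc}\le C$ is $O(C^6X^{-\delta})$.
\end{lemma}

\begin{proof}
Let $z\defeq X^{\eta/1000}$.
Call $\bc$ \emph{exceptional} if $\mf s(\bc)>z^{1/2}$, or if $p^k\mid F^\vee(\bc)$ for some $p\le z$ and $k$ with $p^k>X^{\eta/6}$.
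In the second case we may take $p^k\le zX^{\eta/6}\le C$.
By \eqref{INEQ:s-moment} and \eqref{INEQ:roots}, the number of exceptional $\bc$ with $\norm{\bc}\le C$ is
\[
\ll C^6(z^{-3/4}+zX^{-\eta/288})\ll C^6z^{-3/4}.
\]
For these $\bc$, put $R(\bc)\defeq B(\bc)$.
By \eqref{INEQ:B-crude}, \eqref{INEQ:s-moment} and H\"older, they contribute $O(X^\eps C^6z^{-1/4})$.

Now let $\bc$ be non-exceptional.
Then no $c_j$ is divisible by the square of a prime $p>z$.
So $\beta_{\bc}(p^l)\le64$ for $p>z$, by Lemma~\ref{LEM:local}(3).
As $0<\abs{F^\vee(\bc)}\ll X^{48}$, only $O(1)$ divisors of $(P_0F^\vee(\bc))^3$ are composed of such primes, and their total weight is $O(1)$.
It therefore suffices to bound the part of $B(\bc)$ coming from $z$-smooth $d$.

Let $d$ be $z$-smooth, with $X^\eta<d\le MY$ and $\beta_{\bc}(d)\ne0$.
Every prime power $p^l\,\|\,d$ is at most $X^{\eta/2}$.
This is clear for $l=1$, and for $l\ge2$ it follows from Lemma~\ref{LEM:local}(2) and $l\le3\lfloor l/2\rfloor$.
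So $d=d_1d_2$ with $\gcd(d_1,d_2)=1$ and $X^{\eta/2}<d_1\le X^\eta$, whence
$\beta_{\bc}(d)\ll X^\eps z^{1/2}\beta_{\bc}(d_1)$.
There are $O(X^\eps)$ such $d$, so we may take
\[
R(\bc)\defeq z\sum_{X^{\eta/2}<d_1\le X^\eta}\beta_{\bc}(d_1).
\]
By periodicity and Proposition~\ref{PROP:local-moments}, these values sum to $O(C^6zX^{-\eta/16})$.
\end{proof}

\section{Decay of the oscillatory integrals}
\label{SEC:integral}

For $\bc\ne\bm0$, let
\[
\rho(\bc)\defeq\norm{\bc}^{-3/2}\min_{\pm}\bigl|\,\abs{c_1}^{3/2}\pm\dots\pm\abs{c_6}^{3/2}\bigr|\in[0,6].
\]

\begin{lemma}
\label{LEM:integral}
Let $\bc\ne\bm0$, let $n>0$ be real, and put $T\defeq X\norm{\bc}/n$.
Then for each integer $k\ge0$,
\[
(n\partial_n)^kI_{\bc}(n)\ll_k
\frac{X^6}{(1+T)^2\,(1+T\rho(\bc))\,(1+\norm{\bc}/X^{1/2})^A}.
\]
\end{lemma}

\begin{proof}
Let $r\defeq n/Y$ and $\bm v\defeq X\bc/n$, so that $rT=\norm{\bc}/X^{1/2}$.
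We may assume $r\le M$.
Scaling $\bx$ by $X$ gives
\[
X^{-6}I_{\bc}(n)=\int w(\bx)h(r,F(\bx))e(-\bm v\cdot\bx)\,d\bx.
\]
The substitution $\bx=r\bm u$ makes the exponential independent of $n$.
Differentiating and substituting back, we find that $X^{-6}(n\partial_n)^kI_{\bc}(n)$ is a fixed linear combination of integrals of the same shape.
In each one, $w$ is replaced by a product weight with the same support conditions, and $h(r,y)$ by $(r\partial_r+3y\partial_y)^mh(r,y)$ for some $m\le k$.

For bounded $r$ and $y$, \cite[Lemma~5]{HB96} gives
\[
\partial_r^i\partial_y^jh(r,y)\ll_{i,j} r^{-1-i-j}(1+\abs{y}/r)^{-A}.
\]
Multiply $(r\partial_r+3y\partial_y)^mh$ by a fixed smooth cutoff in $y$ equal to $1$ on the values of $F$ on $[-3,3]^6$.
The Fourier transform $g(\theta)$ of the product, in $y$, then satisfies
$g(\theta)\ll(1+r\abs{\theta})^{-A}$ and $g'(\theta)\ll r(1+r\abs{\theta})^{-A}$.
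It remains to bound
\[
\int_{\RR}g(\theta)\prod_{j}J_j(\theta)\,d\theta,
\qquad J_j(\theta)\defeq\int_{\RR}w_j(x)e(\theta x^3-v_jx)\,dx.
\]

Let $\Theta$ be the set of $\theta\ne0$ with $v_j/\theta\in[\frac12,30]$ for all $j$.
It is an interval, possibly empty, on which $\abs{\theta}\asymp T$.
If $v_j/\theta\notin[\frac12,30]$, integration by parts gives $J_j(\theta)\ll(1+\abs{\theta}+\abs{v_j})^{-A}$.
For $\theta\notin\Theta$ we can choose such a $j$ with $\abs{\theta}+\abs{v_j}\gg\abs{\theta}+T$; when $\abs{\theta}<T/30$, take $\abs{v_j}=T$.
So $\RR\setminus\Theta$ contributes $O((1+T)^{-A})$ for every $A$, which is acceptable.
If $T\le1$, then $\Theta$ contributes $O(1)$, which is also acceptable.

Suppose $T>1$.
On $\Theta$, stationary phase \cite[Theorem~7.7.5]{Hor} gives
\[
J_j(\theta)=\abs{\theta}^{-1/2}a_j(v_j/\theta)\,e\bigl(\pm2\cdot3^{-3/2}\abs{v_j}^{3/2}\abs{\theta}^{-1/2}\bigr)+O(T^{-3/2}),
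\]
where $a_j,a_j'\ll1$ and the sign is constant on $\Theta$.
The error terms contribute $O(T^{-3}(1+rT)^{-A})$ to the integral.
In the product of $g$ and the main terms, the amplitude has supremum and total variation $O(T^{-3}(1+rT)^{-A})$.
The phase has monotonic derivative of size $\gg\rho(\bc)$.
By the trivial bound and the first derivative test, this product contributes
$\ll T^{-3}(1+rT)^{-A}\min(T,1/\rho(\bc))$.
Both contributions are acceptable, since $\rho(\bc)\le6$.
\end{proof}

\section{Truncating the Euler product}
\label{SEC:Euler}

In this section, assume Hypothesis~HW, and fix $t\in\RR$ and $\bc$ with $\norm{\bc}\le X$ and $F^\vee(\bc)\ne0$.
Let
\[
z_p\defeq b_{\bc}(p)p^{-1/2-it},\qquad
\ell_j\defeq2^{1-j}\log X,\qquad
\mcal P_j\defeq\{p:\ell_{j+1}<\log p\le\ell_j\}.
\]
Thus $\abs{z_p}\le\frac12$.
The blocks $\mcal P_j$ with $j\ge0$ partition the primes up to $X^2$, and $\sum_{p\in\mcal P_j}1/p\ll1$.
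For $0\le k\le3$, put
\[
P_{j,k}\defeq\sum_{p\in\mcal P_j}z_p\Bigl(\frac{\log p}{\ell_j}\Bigr)^k,
\qquad
R_j\defeq\sum_{p\in\mcal P_j}\log\abs{1+z_p}=\Re P_{j,0}+O(1).
\]

We also need a continuous partition of the primes.
Let $\phi_j(v)\defeq\max(0,\min(1,2-v/\ell_j))$.
Then $\psi_j\defeq\phi_j-\phi_{j+1}$ is a tent function supported on $[\ell_j/2,2\ell_j]$, and $\sum_{j\ge0}\psi_j=1$ on $(0,\ell_0]$.
Put
\[
Q_j\defeq\sum_p\psi_j(\log p)z_p,
\qquad
D_j\defeq\sum_{\log p\le\ell_j}z_p\,\frac{\log p}{\ell_j}\Bigl(1-\frac{\log p}{\ell_j}\Bigr)^2.
\]
Directly from the definitions, for $j\ge1$,
\begin{align}
Q_j&=2P_{j,1}-P_{j,0}+2P_{j-1,0}-2P_{j-1,1},\label{EQN:Q}\\
\sum_{i>j}Q_i&=\sum_{i>j}P_{i,0}+2P_{j,0}-2P_{j,1},\label{EQN:Qsum}\\
D_j&=\sum_{i\ge j}\bigl(2^{j-i}P_{i,1}-2\cdot4^{j-i}P_{i,2}+8^{j-i}P_{i,3}\bigr).\label{EQN:D}
\end{align}

Write $\exp_k(z)\defeq\sum_{0\le m\le k}z^m/m!$.
This is positive on $\RR$ when $k$ is even.
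We will use the elementary bounds
\begin{align}
\abs{\exp_k(z)}&\le\lambda^{-k}e^{\lambda\abs{z}}&&(0<\lambda\le1),\label{INEQ:Rankin}\\
\abs{e^{-z}\exp_k(z)-1}&\le e^{-k}&&(\abs{z}\le k/10).\label{INEQ:Taylor}
\end{align}

\begin{definition}
Let
\[
\Phi_{\bc}(t)\defeq\prod_{p\le X^2}(1+z_p)e^{-z_p}\cdot\prod_{j\ge0}\exp_{2^{j+1}}(Q_j),
\qquad
\Psi(\bc)\defeq\int_{\RR}\frac{\abs{\Phi_{\bc}(t)}}{(1+\abs{t})^2}\,dt.
\]
Both products are finite, since $Q_j=0$ for large $j$.
\end{definition}

\begin{lemma}
\label{LEM:Mellin}
Let $W$ be smooth and compactly supported in $(0,X^2]$, with Mellin transform $\widetilde W$.
Then
\[
\sum_n\frac{b_{\bc}(n)}{n^{1/2}}W(n)=\frac1{2\pi}\int_{\RR}\widetilde W(it)\Phi_{\bc}(t)\,dt.
\]
\end{lemma}

\begin{proof}
Expand $\Phi_{\bc}(t)$ as an absolutely convergent series in the $n^{-it}$.
Replacing $\exp_{2^{j+1}}$ by $\exp$ adds only terms in which $n$ has more than $2^{j+1}$ prime factors (with multiplicity) exceeding $e^{\ell_{j+1}}$.
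For these terms $n>X^2$.
After all the replacements, the primes $p\le X^2$ contribute exactly $\prod(1+z_p)$.
So the coefficient of $n^{-it}$ in $\Phi_{\bc}(t)$ is $b_{\bc}(n)n^{-1/2}$ for $n\le X^2$.
Now use Mellin inversion.
\end{proof}

The next lemma is our only direct use of Hypothesis~HW.
Let
\[
u_j\defeq\log(X(2+\abs{t}))/\ell_j\ge2^{j-1}.
\]

\begin{lemma}
\label{LEM:GRH}
If $0\le i\le j$ and $\ell_j\ge1$, then $Q_i\ll u_j+\abs{D_j}$.
\end{lemma}

\begin{proof}
Write $-L'/L(s,V_{\bc})=\sum_n\Lambda_{\bc}(n)n^{-s}$, and let $\frac12+i\gamma$ run over the zeros of $\xi$.
Let $g$ be a fixed continuous, piecewise smooth function supported in $[-2,2]$.
Then $\hat g(\tau)\defeq\int g(v)e^{i\tau v}\,dv\ll(1+\abs{\tau})^{-2}$.
For $\ell\ge1$, Weil's explicit formula \cite[\S5.5]{IK} reads
\begin{multline*}
\sum_\gamma\hat g(\ell(\gamma-t))
=\frac1{2\pi}\int_{\RR}\hat g(\ell(\tau-t))\Bigl(\log q_{\bc}+10\Re\frac{\Gamma_{\CC}'}{\Gamma_{\CC}}(1+i\tau)\Bigr)d\tau\\
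-\frac1\ell\sum_n\frac{\Lambda_{\bc}(n)}{n^{1/2}}\Bigl(n^{-it}g\Bigl(\frac{\log n}{\ell}\Bigr)+n^{it}g\Bigl(-\frac{\log n}{\ell}\Bigr)\Bigr).
\end{multline*}
(The formula extends from smooth $g$ by dominated convergence.)

Take $\ell=\ell_m\ge1$ with $m\ge0$.
The integral is $O(u_m)$.
At good primes, \eqref{EQN:trace} and \eqref{EQN:S-via-E} give $\Lambda_{\bc}(p)=-(b_{\bc}(p)+O(p^{-1/2}))\log p$.
The error here, the higher prime powers, and the bad primes together contribute
\[
\ll\frac1\ell\sum_{\log p\le2\ell}\frac{\log p}{p}+\frac1\ell\log\abs{P_0F^\vee(\bc)}\ll u_m.
\]
Therefore
\begin{equation}
\label{EQN:explicit}
\sum_\gamma\hat g(\ell_m(\gamma-t))
=\sum_p\frac{\log p}{\ell_m}\Bigl(z_p\,g\Bigl(\frac{\log p}{\ell_m}\Bigr)+\overline{z_p}\,g\Bigl(-\frac{\log p}{\ell_m}\Bigr)\Bigr)+O(u_m).
\end{equation}

First take $m=j$ and $g(v)=\max(0,1-\abs{v})^2$.
Then $\hat g(\tau)=4(\tau-\sin\tau)/\tau^3\gg(1+\abs{\tau})^{-2}$ on $\RR$.
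As every $\gamma$ is real, \eqref{EQN:explicit} gives
\[
\sum_\gamma(1+\ell_j\abs{\gamma-t})^{-2}\ll u_j+\abs{D_j}.
\]
Next take $m=i$ and $g(v)=\psi_i(\ell_iv)/v$, which is supported on $[\frac12,2]$ and does not depend on $i$ or $X$.
This gives $Q_i\ll u_i+\sum_\gamma(1+\ell_i\abs{\gamma-t})^{-2}$.
Since $\ell_i\ge\ell_j$, the lemma follows.
\end{proof}

Call a scale $j$ \emph{typical} for $(\bc,t)$ if $\abs{P_{j,k}}\le2^{3j/4}$ for $0\le k\le3$.
Let $j_0$ be a sufficiently large absolute constant.
Let $j_1$ be the least $j$ with $\ell_j\le\log\log X$, so that $2^{j_1}\asymp\log X/\log\log X$.
For $j\ge j_1$ we have trivially $P_{j,k}\ll(\log X)^{1/2}$, so all these scales are typical.

\begin{proposition}
\label{PROP:pointwise}
Let $j_0\le j\le j_1$, and suppose every scale $i\ge j$ is typical. Then
\[
\abs{\Phi_{\bc}(t)}\le\exp\Bigl(O(u_j)+\sum_{i>j}R_i\Bigr).
\]
\end{proposition}

\begin{proof}
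By \eqref{EQN:D}, $D_j\ll2^{3j/4}\ll u_j$.
So $Q_i\ll u_j$ for all $i\le j$, by Lemma~\ref{LEM:GRH}.
Using \eqref{INEQ:Rankin} with $\lambda=2^{i-j}$, we get
\[
\prod_{i\le j}\abs{\exp_{2^{i+1}}(Q_i)}
\le\exp\Bigl(O\Bigl(\sum_{i\le j}\bigl(2^i(j-i)+2^{i-j}u_j\bigr)\Bigr)\Bigr)=\exp(O(u_j)).
\]
For $i>j$, \eqref{EQN:Q} gives $\abs{Q_i}\le7\cdot2^{3i/4}\le2^{i+1}/10$.
So by \eqref{INEQ:Taylor} and \eqref{EQN:Qsum},
\[
\prod_{i>j}\abs{\exp_{2^{i+1}}(Q_i)}
\ll\exp\Bigl(\Re\sum_{i>j}P_{i,0}+O(2^{3j/4})\Bigr).
\]
Finally, the product of $\abs{(1+z_p)e^{-z_p}}$ over $\mcal P_i$ equals $\exp(R_i-\Re P_{i,0})$, which is $\exp(O(1))$.
We use the exact value for $i>j$ and the bound for $i\le j$.
\end{proof}

Taking $j=j_1$, and estimating $\sum_{i>j_1}R_i\ll(\log X)^{1/2}$ trivially, we obtain
\begin{equation}
\label{INEQ:Phi-crude}
\Phi_{\bc}(t)\ll(X(2+\abs{t}))^\eps,\qquad\Psi(\bc)\ll X^\eps.
\end{equation}

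\section{Averaging over hyperplanes}
\label{SEC:mean}

Let $H\defeq X^{1/4}$.
By a \emph{cube} we mean a translate of $[0,H)^6$.

\begin{proposition}
\label{PROP:mean}
Assume Hypothesis~HW.
Let $\mcal B\subseteq[-X,X]^6$ be a cube, let $1\le d\le X^\eta$, and let $\bc_0\in\ZZ^6$.
Then
\[
\sum_{\substack{\bc\in\mcal B:\ F^\vee(\bc)\ne0,\\ \bc\equiv\bc_0\bmod d}}\Psi(\bc)
\ll(H/d)^6\,d^{1/8}(\log X)^{1/4}.
\]
\end{proposition}

By \eqref{INEQ:Phi-crude}, the range $\abs{t}>X$ contributes $O(1)$ to each $\Psi(\bc)$.
So fix $t$ with $\abs{t}\le X$; then $u_j\ll2^j$.
It suffices to prove the bound of the proposition for $\abs{\Phi_{\bc}(t)}$ in place of $\Psi(\bc)$, with an extra factor $\log^2(3+\abs{t})$.

\subsection{A majorant of small period}

Put $m_i\defeq2\lceil10\cdot2^{3i/4}\rceil$ and $h_j\defeq\lfloor\eta2^j/16\rfloor$.
As $j_0$ is large,
\begin{equation}
\label{INEQ:length}
2h_j\ell_{j-1}+\sum_{i>j}m_i\ell_i\le\eta\log X\qquad(j\ge j_0).
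\end{equation}
Let $U_{j_0}\defeq1$, and for $j>j_0$ let
$U_j\defeq\sum_{0\le k\le3}\abs{2^{-3(j-1)/4}P_{j-1,k}}^{2h_j}$.
Define
\[
\mcal M_j(\bc)\defeq U_j\prod_{i>j}\exp_{m_i}(R_i).
\]
This makes sense, and is nonnegative, for every $\bc\in\ZZ^6$.

Given $\bc\in\mcal B$ with $F^\vee(\bc)\ne0$, let $j\ge j_0$ be least such that all scales $i\ge j$ are typical.
Then $j\le j_1$, and $U_j\ge1$ by minimality.
For $i>j$ we have $\abs{R_i}\le2^{3i/4}+O(1)\le m_i/10$.
So Proposition~\ref{PROP:pointwise} and \eqref{INEQ:Taylor} give
\begin{equation}
\label{INEQ:majorant}
\abs{\Phi_{\bc}(t)}\ll\sum_{j_0\le j\le j_1}e^{O(2^j)}\mcal M_j(\bc).
\end{equation}

When multiplied out, $\mcal M_j$ is a linear combination of products of the quantities $z_p$, $\overline{z_p}$, $\log\abs{1+z_p}$.
Each of these has modulus at most $1$ and depends only on $\bc\bmod p$.
By \eqref{INEQ:length}, each product has period at most $X^\eta$, and the absolute values of the coefficients sum to at most $4X^\eta$.
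A residue class modulo $d'\le X^{2\eta}$ has $(H/d')^6(1+O(d'/H))$ points in $\mcal B$.
Hence
\begin{equation}
\label{EQN:transfer}
\sum_{\bc\in\mcal B:\ \bc\equiv\bc_0\bmod d}\mcal M_j(\bc)=(H/d)^6\bigl(\EE[\mcal M_j]+O(X^{3\eta}/H)\bigr),
\end{equation}
where now $\EE$ is the mean over the class $\bc_0\bmod d$.
The error terms are harmless in \eqref{INEQ:majorant}, since $2^{j_1}=o(\log X)$.

\subsection{The random model}

With respect to $\EE$, the $z_p$ are independent.
They are constant for $p\mid d$, and Proposition~\ref{PROP:local-moments} applies for $p\nmid d$.

Let $\Xi$ be $R_i$, or the real or imaginary part of some $P_{i,k}$.
Then $\Xi$ is a sum over $p\in\mcal P_i$ of independent terms of size $O(p^{-1/2})$.
Those with $p\nmid d$ have mean $O(1/p)$.
At most $2^i$ primes of $\mcal P_i$ divide $d$, and by Cauchy they contribute $O(2^{i/2})$.
So Hoeffding's inequality gives, for $m\ge1$,
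\begin{equation}
\label{INEQ:Hoeffding}
\EE[\abs{\Xi}^m]^{1/m}\ll m^{1/2}+2^{i/2},
\qquad
\EE[e^{2\abs{\Xi}}]\le\exp(O(2^{i/2})).
\end{equation}
In particular, for $j>j_0$,
\begin{equation}
\label{INEQ:rare}
\EE[U_j]\le4\,O(2^{-j/4})^{2h_j}\ll2^{-\eta j2^j/128}.
\end{equation}
Also, $\abs{e^x-\exp_m(x)}\le\abs{x}^{m+1}e^{\abs{x}}/(m+1)!$ for real $x$.
So by Cauchy and \eqref{INEQ:Hoeffding}, for $i>j_0$,
\begin{equation}
\label{INEQ:back-to-exp}
\EE[\exp_{m_i}(R_i)]-\EE[e^{R_i}]
\le O(2^{i/2}/m_i)^{m_i+1}\exp(O(2^{i/2}))\le e^{-m_i}.
\end{equation}

It remains to estimate $\EE[e^{R_i}]=\prod_{p\in\mcal P_i}\EE[\abs{1+z_p}]$.
For $\abs{z}\le\frac12$ we have
$\abs{1+z}=1+\Re z+\frac12(\Im z)^2+O(\abs{z}^3)$.
So Proposition~\ref{PROP:local-moments} gives $\EE[\abs{1+z_p}]\le\pi_p$, where
\[
\pi_p\defeq
\begin{cases}
1+\dfrac{\sin^2(t\log p)}{2p}+\dfrac{K'}{p^{3/2}}&\text{if }p\nmid d,\\[2mm]
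1+Kp^{-1/2}&\text{if }p\mid d,
\end{cases}
\]
for an absolute constant $K'>0$.
Since every $\pi_p\ge1$, independence and \eqref{INEQ:back-to-exp} give
\[
\EE[\mcal M_j]\ll\EE[U_j]\prod_{p\le X^2}\pi_p.
\]
Now $\sum_{p\le X^2}p^{-1}\cos(\tau\log p)=\log\abs{\zeta(1+1/\log X+i\tau)}+O(1)$ uniformly in $\tau\in\RR$, and $1/\zeta(\sigma+i\tau)\ll\log^7(3+\abs{\tau})$ for $\sigma>1$.
Therefore
\begin{equation}
\label{INEQ:quarter}
\prod_{p\le X^2}\pi_p
\ll d^{1/8}\exp\Bigl(\sum_{p\le X^2}\frac{1-\cos(2t\log p)}{4p}\Bigr)
\ll d^{1/8}(\log X)^{1/4}\log^2(3+\abs{t}).
\end{equation}
By \eqref{INEQ:rare}, $\sum_je^{O(2^j)}\EE[U_j]\ll1$.
Proposition~\ref{PROP:mean} now follows from \eqref{INEQ:majorant}, \eqref{EQN:transfer} and \eqref{INEQ:quarter}.
\qed

\section{Assembling the delta method}
\label{SEC:end}

Let $\omega(\bc)\defeq(\rho(\bc)+(\log X)^{-2})^{-1/2}$, so that $1\ll\omega(\bc)\le\log X$.

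\begin{lemma}
\label{LEM:Sigma}
Assume Hypothesis~HW. If $\norm{\bc}\le X$ and $F^\vee(\bc)\ne0$, then
\[
\Sigma_{\bc}\ll\frac{X}{\norm{\bc}^2(1+\norm{\bc}/X^{1/2})^A}\,\omega(\bc)B(\bc)\Psi(\bc).
\]
\end{lemma}

\begin{proof}
Fix a smooth $\nu$ supported in $[\frac12,2]$ with $\sum_N\nu(n/N)=1$ for $n\ge1$, where $N$ runs over $1,2,4,\ldots$.
Put $W_N(n)\defeq Y^{-2}\nu(n/N)n^{-2}I_{\bc}(n)$, so that
\[
\Sigma_{\bc}=\sum_{N\le2MY}\sum_nS^\natural_{\bc}(n)n^{-1/2}W_N(n).
\]
Let $T_N\defeq X\norm{\bc}/N$; then $Y^{-2}N^{-2}X^6=XT_N^2/\norm{\bc}^2$.
By Lemma~\ref{LEM:integral} and two integrations by parts,
\[
\widetilde W_N(it)\ll\frac{X}{\norm{\bc}^2(1+\norm{\bc}/X^{1/2})^A}\cdot
\frac{T_N^2}{(1+T_N)^2(1+T_N\rho(\bc))}\cdot\frac1{(1+\abs{t})^2}.
\]
The middle factor sums over $N$ to $O(\min(\log X,\log(2+1/\rho(\bc))))$, which is $O(\omega(\bc))$.
Now apply \eqref{INEQ:split}, in which only $d\le MY$ occur, and then Lemma~\ref{LEM:Mellin}.
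The Mellin transform of $n\mapsto W_N(dn)$ at $it$ is $d^{-it}\widetilde W_N(it)$, whose modulus does not depend on $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:generic}]
All sums below are restricted to $F^\vee(\bc)\ne0$.
The range $\norm{\bc}>X^{2/3}$ contributes $O(1)$, by Lemma~\ref{LEM:integral} and the trivial bound $\abs{S_{\bc}(n)}\le n^7$.
By Lemma~\ref{LEM:Sigma}, \eqref{INEQ:B-crude}, \eqref{INEQ:s-moment} and \eqref{INEQ:Phi-crude}, the range $\norm{\bc}\le X^{3/8}$ contributes
\[
\ll X^{1+\eps}\max_{1\le C\le X^{3/8}}C^{-2}(C+X^{1/4})^6\ll X^{5/2+\eps}.
\]
For $X^{3/8}\le C\le X^{2/3}$, we claim that
\begin{equation}
\label{INEQ:shell}
\sum_{C<\norm{\bc}\le2C}\omega(\bc)B(\bc)\Psi(\bc)\ll C^6(\log X)^{1/4}.
\end{equation}
This suffices by Lemma~\ref{LEM:Sigma}, since $XC^4(1+C/X^{1/2})^{-5}$ sums to $O(X^3)$ over dyadic $C$.

To prove \eqref{INEQ:shell}, insert Lemma~\ref{LEM:bad}.
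By \eqref{INEQ:Phi-crude}, the term $R(\bc)$ contributes $O(C^6X^{-\delta+\eps})$.
For the other term, cover the shell by disjoint cubes $\mcal B$ that meet it.
Since $\beta_{\bc}(d)$ depends only on $\bc\bmod d$, Propositions~\ref{PROP:mean} and~\ref{PROP:local-moments} give
\[
\sum_{\bc\in\mcal B}\Psi(\bc)\sum_{d\le X^\eta}\beta_{\bc}(d)
\ll H^6(\log X)^{1/4}\sum_{d\ge1}d^{1/8}\,\EE[\beta_{\bc}(d)]
\ll H^6(\log X)^{1/4}.
\]
On each cube, $\rho$ varies by $O(H/C)=O(X^{-1/8})$, so $\omega$ varies by a bounded factor.
It is therefore enough to show that $\omega$ sums to $O(C^6)$ over all integer points with $C/2\le\norm{\bc}\le3C$.
For $\lambda>0$, at most $O(C^6(\lambda+1/C))$ of these points have $\rho(\bc)\le\lambda$, as one sees by fixing every coordinate except a largest one.
Summing over dyadic $\lambda\ge(\log X)^{-2}$ with weight $\lambda^{-1/2}$ gives the required bound.
\end{proof}

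\begin{proof}[Proof of Theorem~\ref{THM:main}]
Choose a smooth $w_0\ge0$ supported in $[\frac12,3]$, with $w_0\ge1$ on $[1,2]$.
Let $w(\bx)\defeq\prod_{1\le j\le3}w_0(x_j)w_0(-x_{j+3})$, and let $f_X(\alpha)\defeq\sum_{X<x\le2X}e(\alpha x^3)$.
By \eqref{EQN:delta}, \eqref{EQN:dual} and Theorem~\ref{THM:generic},
\[
\int_0^1\abs{f_X(\alpha)}^6\,d\alpha
\le\sum_{F(\bx)=0}w(\bx/X)\ll X^3(\log(2+X))^{1/4}
\]
for large $X$, and hence for all $X\ge\frac12$.
Now $N_F(X)^{1/6}$ is the $L^6[0,1]$ norm of
\[
\sum_{\abs{x}\le X}e(\alpha x^3)=1+2\Re\sum_{k\ge1:\,2^k\le2X}f_{X/2^k}(\alpha).
\]
By Minkowski's inequality, $N_F(X)^{1/6}\ll1+\sum_{k\ge1}(X/2^k)^{1/2}(\log X)^{1/24}$, as required.
\end{proof}

\end{document}
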